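\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\H{\mathcal H}
\def\M{\mathcal M}
\def\eps{\varepsilon}
\def\res{\mathbin{\llcorner}}
\DeclareMathOperator{\dive}{div}

\title[Components of Mumford-Shah minimizers]{Finitely many components for minimizers\\ of the Mumford-Shah functional\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, the discontinuity set of a minimizer of the Mumford-Shah functional with a $C^1$ image has only finitely many connected components that do not reach the boundary of the domain. In the plane this property implies the Mumford-Shah conjecture, by a theorem of Bonnet.
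\end{abstract}

\maketitle

\section{Introduction}

The unknown in a free discontinuity problem is a function together with the closed set across which it may jump. The model case is the energy proposed by Mumford and Shah for image segmentation \cite{MuS}. Let $n\ge 2$, let $X$ be either $\R^n$ or a flat $n$-dimensional torus, and fix an open set $\Omega\subset X$, a number $\alpha>0$, and an image $g\in L^2(\Omega)\cap L^\infty(\Omega)$. For $K\subset\Omega$ relatively closed and $u\in W^{1,2}(\Omega\setminus K)$, set
\[
MS_g(u,K):=\int_{\Omega\setminus K}|\nabla u|^2+\alpha\int_\Omega|u-g|^2+\H^{n-1}(K).
\]
A weight in front of the last term can be removed by multiplying $u$ and $g$ by a constant. We call \emph{minimizer} a pair of least energy, with no condition imposed on $\partial\Omega$. Closed $\H^{n-1}$-negligible sets can be added to $K$ at no cost, so we always assume that $K$ is the support in $\Omega$ of the measure $\H^{n-1}\res K$.

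The existence theory goes back to \cite{DCL}; see also \cite{AFP,Dav}. The study of regularity has been guided by the following statement from \cite{MuS}.

\smallskip
\textbf{Conjecture (Mumford-Shah):} \textit{If $n=2$, then $K$ is locally a finite union of $C^1$ arcs.}
\smallskip

Bonnet \cite{Bon} proved that the conjecture holds as soon as $K$ has locally finitely many connected components (see also \cite[Corollary 1.3.4]{DLFbook}). De Lellis and Focardi \cite{DLF} showed that it is equivalent to a weak $L^4$ estimate for $\nabla u$. It has recently been proved by Deangelis \cite{Dea}; see also \cite{OAI}.

Both reformulations make sense in any dimension. Concerning the gradient, De Giorgi \cite{DeG} conjectured that $\nabla u\in L^p_{\rm loc}$ for all $p<4$. De Philippis and Figalli \cite{DPF} proved this for some $p>2$, and by \cite{AFH} it follows that the singular points of $K$ form a set of dimension less than $n-1$.

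Concerning the number of components, we know of no published bound for $n\geq 3$. Partial regularity does not prevent infinitely many components from accumulating on the singular set, and a component of large diameter could have arbitrarily small area. Moreover, the proof in \cite{Dea} relies on the planar Hodge decomposition and on planar classification theorems for blow-ups.

The purpose of this note is to bound the number of components in every dimension, for $C^1$ images. We denote by $D^su=(u^+-u^-)\,\nu\,\H^{n-1}\res K$ the jump part of the derivative of $u$.

\begin{theorem}\label{thm:main}
Let $(u,K)$ be a minimizer of $MS_g$. Let $U\subset\Omega$ be an open set such that $g\in C^1(U)$ and
\[
|\nabla g(x)|\le L,\qquad |\nabla g(x)-\nabla g(y)|\le\omega(|x-y|)\qquad\forall\,x,y\in U,
\]
where $\omega$ is nondecreasing and $\omega(0^+)=0$. There is a constant $\bar c>0$, depending only on $X$, $\|g\|_\infty$, $L$, and $\omega$, such that every connected component $\Gamma$ of $K$ which is a compact subset of $U$ satisfies
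\begin{equation}\label{eq:main}
\bar c\ \le\ \H^{n-1}(\Gamma)\ \le\ \int_\Gamma\nabla g\cdot dD^su .
\end{equation}
In particular, there are at most $\alpha\|g\|_2^2/\bar c$ such components.
\end{theorem}

The constant $\bar c$ depends neither on $\alpha$ nor on $\Omega$, and $\partial\Omega$ may be arbitrarily rough. The proof uses no blow-up and no $\eps$-regularity theorem, and $\bar c$ can be computed from \eqref{eq:sigma} below.

\begin{corollary}\label{cor}
Let $(u,K)$ be a minimizer of $MS_g$.
\begin{enumerate}
\item[(i)] If $\Omega\subset\R^n$ is bounded, $\partial\Omega$ has finitely many components, and $g\in C^1(\overline\Omega)$, then $K\cup\partial\Omega$ has finitely many components.
\item[(ii)] If $\Omega=X$ and $g\in C^1_c(X)$, then $K$ has finitely many components.
\item[(iii)] If $\Omega\subset\R^n$ is a rectangular box, $g\in C^1(\overline\Omega)$, and $\partial_\nu g=0$ on the faces, then $\overline K$ has finitely many components.
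\item[(iv)] If $\Omega\subset \R^n$ is bounded and $g$ is locally constant outside a closed set $S\subset\overline\Omega$, then every component of $K\cup S\cup\partial\Omega$ meets $S\cup\partial\Omega$.
\end{enumerate}
\end{corollary}

We also treat the energy without the term $\alpha\int|u-g|^2$. As in \cite{DPF}, let $\M(B_2)$ be the class of pairs that minimize $\int|\nabla u|^2+\H^{n-1}(K)$ with respect to perturbations supported in a ball $B\Subset B_2\subset\R^n$.

\begin{theorem}\label{thm:local}
Let $(u,K)\in\M(B_2)$ with $|u|\le M$. Every component of $K$ contained in $B_1$ has $\H^{n-1}$ measure at least $c(n,M)>0$. In particular, there are at most $C(n,M)$ such components.
\end{theorem}

The idea of translating an isolated compact part of $K$ is due to Deangelis \cite{Dea}, who also splits a derivative of $u$ into two harmonic functions, in the way we split $u$ below. The mechanism behind it is Earnshaw's classical observation that a harmonic interaction admits no stable equilibrium \cite{Ear}. In \cite{Dea} the conclusion comes from the equality case of a second variation inequality, through unique continuation. We replace that step with two quantitative arguments, valid in all dimensions. The first exploits the sign of the zeroth order term in the equation for $u$, and the second combines translations with a dilation.

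Our results have the following limits. They do not improve the exponent of \cite{DPF}, and De Giorgi's conjecture for $p<4$ remains open when $n\ge3$. Theorem \ref{thm:main} says nothing about components that meet the region where $g$ is not $C^1$. Finally, except in Corollary \ref{cor}(iii), we do not count separately the components of $K$ that reach the boundary.

\section{Preliminaries}

The letter $C$ denotes a dimensional constant that may change from line to line. For a function in $SBV$ we write $Dw=\nabla w\,dx+D^sw$, and $J_w$ is its jump set. We first recall the standard facts that we need.

\begin{proposition}\label{properties}
Let $(u,K)$ be a minimizer of $MS_g$, or a bounded element of $\M(B_2)$. In the second case set $\alpha=0$ and $\Omega=B_2$.
\begin{enumerate}
\item[(i)] We have $u\in SBV_{\rm loc}(\Omega)$ and $|D^su|\le 2\|u\|_\infty\,\H^{n-1}\res K$. For a minimizer, $\|u\|_\infty\le\|g\|_\infty$.
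\item[(ii)] For all $\varphi\in W^{1,2}(\Omega\setminus K)$, with compact support in $B_2$ in the second case,
\[
\delta(\varphi):=\int_\Omega\nabla u\cdot\nabla\varphi+\alpha(u-g)\varphi=0 .
\]
\item[(iii)] If $(u,K)\in\M(B_2)$, then $\H^{n-1}(K\cap B_\varrho(x))\le C\varrho^{n-1}$ for all $x\in B_1$ and $\varrho<1$.
\item[(iv)] For a minimizer there are $\theta,\varrho_0>0$ such that $\H^{n-1}(K\cap B_\varrho(x))\ge\theta\varrho^{n-1}$ whenever $x\in K$, $\varrho\le\varrho_0$, and $B_\varrho(x)\subset\Omega$.
\item[(v)] If $\Omega$ is bounded, the minimum of $MS_g$ equals the minimum of $MS_g(v,J_v)$ over $v\in SBV(\Omega)$. Every solution $v$ of the latter problem, paired with the support of $\H^{n-1}\res J_v$, is a minimizer.
\end{enumerate}
\end{proposition}

\begin{proof}
The $L^\infty$ bound follows by truncation, and the rest of (i) is \cite[Proposition 4.4]{AFP}. For (ii), compare with $(u+t\varphi,K)$. Point (iii) is \cite[Lemma 7.19]{AFP}. Points (iv) and (v) are proved in \cite{DCL}; see also \cite[Chapter 7]{AFP}.
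\end{proof}

We call \emph{piece} of $K$ a nonempty compact subset which is relatively open in $K$. By our convention on $K$, a piece has positive and finite $\H^{n-1}$ measure. The next lemma, essentially \cite[Section 3]{Dea}, reduces both theorems to statements about pieces.

\begin{lemma}\label{lem:top}
Let $U\subset\Omega$ be open, and let $\Gamma\subset U$ be a compact component of $K$. Then $\Gamma$ is the intersection of a decreasing sequence of pieces contained in $U$.
\end{lemma}

\begin{proof}
Let $W_k$ be the open $1/k$-neighborhood of $\Gamma$, with $k$ so large that $W_k\Subset U$. Then $\Gamma$ is a component of the compact set $K\cap\overline W_k$. Hence it is the intersection of the relatively open and closed subsets of $K\cap\overline W_k$ that contain it \cite[Theorem 6.1.23]{Eng}. By compactness, one of these subsets is disjoint from $\partial W_k$, so it is a piece $P_k$ with $\Gamma\subset P_k\subset W_k$. The finite intersections of the sets $P_k$ form the required sequence.
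\end{proof}

We need a variant of the Poincar\'e inequality in $SBV$ from \cite{DCL}.

\begin{lemma}\label{lem:poincare}
Let $B$ be a ball of radius $r$, let $w\in SBV(B)$, and let $m$ be a median of $w$ in $B$. Then
\[
\int_B|w-m|\le Cr\int_B|\nabla w|+C\,\H^{n-1}(J_w\cap B)^{\frac1{n-1}}\,|D^sw|(B).
\]
\end{lemma}

\begin{proof}
Write the perimeter of $\{w>s\}$ in $B$ as $p(s)+q(s)$, where $q(s)$ is the part carried by $J_w$. By the coarea formula,
\[
\int_\R p(s)\,ds=\int_B|\nabla w|,\qquad \int_\R q(s)\,ds=|D^sw|(B).
\]
Let $v(s)$ be the smaller of the volumes of $B\cap\{w>s\}$ and $B\cap\{w\le s\}$. The relative isoperimetric inequality gives $v^{(n-1)/n}\le C(p+q)$. If $q\le p$, then $v\le Cv^{1/n}p\le Crp$. Otherwise,
\[
v\le Cq^{\frac n{n-1}}\le C\,\H^{n-1}(J_w\cap B)^{\frac1{n-1}}\,q .
\]
Since $\int_\R v(s)\,ds=\int_B|w-m|$, it suffices to integrate in $s$.
\end{proof}

The last lemma says that a continuous field does little work on a crack of small area, whatever the shape of the crack. This is in the spirit of the planar results on crack initiation in \cite{CGP}.

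\begin{lemma}[Small cracks]\label{lem:small}
There is $A_0=A_0(X)\in(0,1)$ with the following property. Let $H\subset X$ be compact, with $A:=\H^{n-1}(H)\in(0,A_0)$. Let $w\in SBV_{\rm loc}(X)$ satisfy $\nabla w\in L^2(X)$ and $|D^sw|\le\Lambda\,\H^{n-1}\res H$. If $V:H\to\R^n$ is bounded by $L$ and has modulus of continuity $\omega$, then
\[
\Big|\int V\cdot dD^sw\Big|\le\sigma(A)\big(A+\|\nabla w\|_2^2\big),
\]
where
\begin{equation}\label{eq:sigma}
\sigma(A):=\Lambda\,\omega\big(6A^{\frac1{2(n-1)}}\big)+CL(1+\Lambda)A^{\frac1{2n(n-1)}} .
\end{equation}
\end{lemma}

\begin{proof}
Set $\eps:=A^{1/(2n)}$ and $\varrho:=(A/\eps)^{1/(n-1)}$, so that
\[
\varrho\le\varrho/\eps=A^{\frac1{2(n-1)}}.
\]
If $X$ is a torus, we take $A_0$ so small that $7\varrho$ is less than the injectivity radius.

\medskip\noindent
\textit{Step 1: a covering.} At $\H^{n-1}$-a.e.\ point, the upper $(n-1)$-dimensional density of $H$ is at least $2^{1-n}$. Hence, if $A_0$ is small, for $\H^{n-1}$-a.e.\ $x\in H$ there is a largest $r_x\in(0,\varrho]$ such that
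\[
\H^{n-1}(H\cap B_{r_x}(x))\ge\eps r_x^{n-1}.
\]
By Vitali's lemma we can select among these balls a countable disjoint family $B_i=B_{r_i}(x_i)$ such that the balls $5B_i$ cover almost all of $H$. Disjointness and the maximality of $r_i$ give
\begin{equation}\label{eq:balls}
\sum_i\eps r_i^{n-1}\le A,\qquad \H^{n-1}(H\cap 6B_i)\le\eps(6r_i)^{n-1}.
\end{equation}
By the first inequality, we may order the balls so that $r_1\ge r_2\ge\dots$

Choose $\zeta_i\in C_c^\infty(6B_i)$ with $0\le\zeta_i\le1$, $\zeta_i=1$ on $5B_i$, and $|\nabla\zeta_i|\le2/r_i$. Set
\[
\phi_i:=\zeta_i\prod_{k<i}(1-\zeta_k).
\]
Then $\sum_i\phi_i=1$ almost everywhere on $H$. Since the balls $B_k$ are disjoint, for every $l\geq0$ a given point lies in at most $C$ balls $6B_k$ with $2^lr_i\le r_k<2^{l+1}r_i$. Summing over $l$, we get $|\nabla\phi_i|\le C/r_i$.

\medskip\noindent
\textit{Step 2: the estimate.} Let $m_i$ be a median of $w$ in $6B_i$. Integrating by parts,
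\[
\int\phi_i\,dD^sw=-\int(w-m_i)\nabla\phi_i-\int\phi_i\nabla w .
\]
Thus Lemma \ref{lem:poincare} and \eqref{eq:balls} yield
\[
\Big|\int\phi_i\,dD^sw\Big|\le C\int_{6B_i}|\nabla w|+C\Lambda\,\eps^{\frac1{n-1}}\,\eps r_i^{n-1}.
\]
The integral on the right is at most $C$ times the integral over $B_i$ of the maximal function of $|\nabla w|$. The balls $B_i$ are disjoint, and their total volume is at most $C\sum_i r_i^n\le C\varrho A/\eps$. Hence the maximal inequality in $L^2$ gives
\begin{align*}
\sum_i\Big|\int\phi_i\,dD^sw\Big|&\le C(\varrho A/\eps)^{1/2}\|\nabla w\|_2+C\Lambda\,\eps^{\frac1{n-1}}A\\
&\le C(1+\Lambda)A^{\frac1{2n(n-1)}}\big(A+\|\nabla w\|_2^2\big).
\end{align*}
Finally, $|V-V(x_i)|\le\omega(6\varrho)$ on $H\cap6B_i$, so that
\[
\Big|\int V\cdot dD^sw\Big|\le L\sum_i\Big|\int\phi_i\,dD^sw\Big|+\Lambda\,\omega(6\varrho)A .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

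Fix a piece $K_0\subset U$, and set
\[
K_1:=K\setminus K_0,\qquad A:=\H^{n-1}(K_0),\qquad \mu:=D^su\res K_0 .
\]
Since $K_1$ is relatively closed, there is $\chi\in C_c^\infty(U\setminus K_1)$ equal to $1$ in an open neighborhood $O$ of $K_0$. We have no control on the size of $O$, and no constant will depend on it. For functions defined on $X$ we write
\[
\langle v,w\rangle:=\int_X\nabla v\cdot\nabla w+\alpha\,vw,\qquad\|w\|^2:=\langle w,w\rangle .
\]
Let $\psi\in W^{1,2}(X)$ be the solution of $\langle\psi,\varphi\rangle=\langle\chi u,\varphi\rangle$ for all $\varphi\in W^{1,2}(X)$, and define
\[
u_0:=\chi u-\psi\ \text{ in }X,\qquad u_1:=u-u_0=(1-\chi)u+\psi\ \text{ in }\Omega,\qquad E:=\|u_0\|^2 .
\]
Then $u_0\in SBV_{\rm loc}(X)\cap W^{1,2}(X\setminus K_0)$, $D^su_0=\mu$, and $u_1\in W^{1,2}(\Omega\setminus K_1)$. Moreover,
\begin{equation}\label{eq:orth}
\langle u_0,\varphi\rangle=0\qquad\forall\,\varphi\in W^{1,2}(X).
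\end{equation}

Here is the plan. The function $u_0$ is the double layer potential generated by the jump of $u$ on $K_0$, while $u_1$ does not jump on $K_0$. We show that $(u_0,K_0)$ solves a minimum problem on the whole of $X$, in which $\nabla u_1$ acts as an external field (Lemma \ref{lem:compare}). Removing the piece gives $A\le E$. Translating it changes only its interaction with the external field, and this interaction solves an elliptic equation with a zeroth order term. The maximum principle then bounds $E$ by the work of $\nabla g$ on the jump (Lemma \ref{lem:key}). If $A$ were small, this work would be much smaller than $E$ by Lemma \ref{lem:small}.

We say that $(w,H)$ is \emph{admissible} if $H\subset O$ is compact, $\H^{n-1}(H)<\infty$, and $w\in SBV_{\rm loc}(X)\cap W^{1,2}(X\setminus H)$.

\begin{lemma}\label{lem:compare}
The function $u_1$ belongs to $C^2(U\setminus K_1)$, and
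\begin{equation}\label{eq:u1}
\Delta u_1=\alpha(u_1-g)\quad\text{in }U\setminus K_1,\qquad\int\nabla u_1\cdot d\mu=E .
\end{equation}
Moreover, every admissible pair $(w,H)$ satisfies
\begin{equation}\label{eq:compare}
\|w\|^2-2\int\nabla u_1\cdot dD^sw+\H^{n-1}(H)\ \ge\ A-E .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1.} If $\varphi\in C_c^\infty(U\setminus K_1)$, then Proposition \ref{properties}(ii) and \eqref{eq:orth} give
\[
\int\nabla u_1\cdot\nabla\varphi+\alpha(u_1-g)\varphi=\delta(\varphi)-\langle u_0,\varphi\rangle=0 .
\]
This is the equation in \eqref{eq:u1}. Since $g\in C^1(U)$, interior regularity gives $u_1\in C^2(U\setminus K_1)$.

\medskip\noindent
\textit{Step 2.} We claim that, for every admissible pair,
\begin{equation}\label{eq:green}
\delta(w)-\langle u_0,w\rangle=-\int\nabla u_1\cdot dD^sw .
\end{equation}
Indeed, $(1-\chi)w\in W^{1,2}(X)$, so both terms on the left vanish on this function. We may therefore replace $w$ by $\chi w$, which has compact support in $U\setminus K_1$ and the same jump part as $w$. By Step 1, the left hand side equals
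\[
\int\nabla u_1\cdot\nabla(\chi w)+\int\chi w\,\Delta u_1=\int\nabla u_1\cdot\nabla(\chi w)-\int\nabla u_1\cdot dD(\chi w),
\]
and \eqref{eq:green} follows. Since $\delta(u_0)=0$ by Proposition \ref{properties}(ii), the choice $w=u_0$ gives the second identity in \eqref{eq:u1}.

\medskip\noindent
\textit{Step 3.} We compare $(u,K)$ with $(u_1+w,K_1\cup H)$. Note that $u_1+w=u+(w-u_0)$. Expanding the squares and using $\Omega\subset X$, we obtain
\begin{align*}
0&\le\|w-u_0\|^2+2\delta(w-u_0)+\H^{n-1}(H)-A\\
&=\|w\|^2+E+2\big(\delta(w)-\langle u_0,w\rangle\big)+\H^{n-1}(H)-A .
\end{align*}
By \eqref{eq:green}, this is \eqref{eq:compare}.
\end{proof}

\begin{lemma}\label{lem:key}
We have $\displaystyle A\le E\le\int\nabla g\cdot d\mu$.
\end{lemma}

\begin{proof}
The first inequality is \eqref{eq:compare} with $w=0$ and $H=\emptyset$.

For the second, let $h\in\R^n$ be so small that $K_0+h\subset O$, and define
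\[
f(h):=\int\nabla u_1(x+h)\cdot d\mu(x).
\]
We apply \eqref{eq:compare} with $w=u_0(\cdot-h)$ and $H=K_0+h$. Since $\|w\|^2=E$ and $\H^{n-1}(H)=A$, we find
\[
f(h)\le E=f(0).
\]
On the other hand, by \eqref{eq:u1},
\[
\Delta f(h)=\alpha f(h)-\alpha\int\nabla g(x+h)\cdot d\mu(x)
\]
in the sense of distributions near the origin, and the right hand side is continuous in $h$. If it were positive at $h=0$, the averages of $f$ over small spheres centered at the origin would be strictly larger than $f(0)$, which is impossible. Therefore $\alpha E\le\alpha\int\nabla g\cdot d\mu$, and we conclude because $\alpha>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K_0\subset U$ be a piece with $A<A_0$. By Proposition \ref{properties}(i), we can apply Lemma \ref{lem:small} with $w=u_0$, $H=K_0$, $V=\nabla g$, and $\Lambda=2\|g\|_\infty$. Together with Lemma \ref{lem:key}, this gives
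\[
E\le\int\nabla g\cdot d\mu\le\sigma(A)(A+E)\le2\sigma(A)E .
\]
Since $E\ge A>0$, we deduce that $\sigma(A)\ge1/2$.

Choose $\bar c\in(0,A_0)$ such that $\sigma(\bar c)<1/2$. As $\sigma$ is nondecreasing, every piece $K_0\subset U$ satisfies
\[
\bar c\le\H^{n-1}(K_0)\le\int_{K_0}\nabla g\cdot dD^su .
\]
Passing to the limit along the pieces given by Lemma \ref{lem:top}, we obtain \eqref{eq:main}. The bound on the number of components follows because they are disjoint and
\[
\H^{n-1}(K)\le MS_g(0,\emptyset)=\alpha\|g\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (i), a component of $K\cup\partial\Omega$ either contains a component of $\partial\Omega$ or is a compact component of $K$. So it suffices to apply Theorem \ref{thm:main} with $U=\Omega$.

In case (ii), Proposition \ref{properties}(iv) and the finiteness of $\H^{n-1}(K)$ show that $K$ is compact. Hence Theorem \ref{thm:main} with $U=X$ applies to all components.

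In case (iii), extend $u$ and $g$ by even reflections to the torus made of $2^n$ copies of $\Omega$. The extended image is $C^1$. The extended function belongs to $SBV$ and has no jump across the faces, so its energy is at most $2^nMS_g(u,K)$. Restricting any competitor to each copy of $\Omega$ shows that it cannot have lower energy. By Proposition \ref{properties}(v) we obtain a minimizer on the torus, whose discontinuity set is the union of the reflected copies of $\overline K$. This set has finitely many components by (ii), and the folding map sends it continuously onto $\overline K$.

In case (iv), a component that misses $S\cup\partial\Omega$ would be a compact component of $K$ contained in $U=\Omega\setminus S$. This contradicts \eqref{eq:main}, since $\nabla g=0$ in $U$.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}

When $\alpha=0$ the function $f$ of Lemma \ref{lem:key} is harmonic, and translations alone give no contradiction. We therefore add two more variations. A dilation of a small piece shows that the external field must vary along it by a definite amount. This variation can then be used to lower the energy, by translating the piece and modulating its jump at the same time.

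Let $(u,K)\in\M(B_2)$ with $|u|\le M$, and fix a piece $K_0\subset B_1$. We keep the notation $K_1,A,\mu,\chi,O$ and $\langle\cdot,\cdot\rangle$ of Section \ref{sec:main}, with $X=\R^n$, $U=B_1$, and $\alpha=0$. Let $G$ be the fundamental solution of $-\Delta$, and set
\[
\psi:=-\dive\big(G*\nabla(\chi u)\big),\qquad u_0:=\chi u-\psi=-\dive(G*\mu),
\]
\[
u_1:=u-u_0,\qquad E:=\|u_0\|^2 .
\]
Here $\nabla\psi$ is the $L^2$ projection of $\nabla(\chi u)$ onto gradients. Hence \eqref{eq:orth} holds for all $\varphi\in W^{1,2}_{\rm loc}(\R^n)$ with $\nabla\varphi\in L^2$. In the definition of admissible pairs, we replace the condition $w\in L^2$ by $w\in L^2_{\rm loc}$.

Fix $\zeta\in C_c^\infty(B_{7/4})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{5/4}$, and set $R:=B_{7/4}\setminus \overline B_{5/4}$.

\begin{lemma}\label{lem:local}
The function $u_1$ is harmonic in $B_2\setminus K_1$, and $\int\nabla u_1\cdot d\mu=E$. Every admissible pair $(w,H)$ satisfies
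\begin{equation}\label{eq:compare2}
\|w\|^2-2\int\nabla u_1\cdot dD^sw+\H^{n-1}(H)+C\|w-u_0\|_{W^{1,2}(R)}^2\ \ge\ A-E .
\end{equation}
Moreover, if $A<1$,
\begin{equation}\label{eq:far}
\|u_0\|_{C^2(B_2\setminus B_{9/8})}\le CMA,\qquad\int_{B_2}u_0^2\le CM^2A^{1+\frac1{2(n-1)}} .
\end{equation}
\end{lemma}

\begin{proof}
Steps 1 and 2 of the proof of Lemma \ref{lem:compare} apply with $\delta(\zeta w)$ in place of $\delta(w)$, since $(\zeta-\chi)w\in W^{1,2}(\R^n)$ has compact support in $B_2$. They give the first two assertions, together with
\[
\delta(\zeta w)-\langle u_0,w\rangle=-\int\nabla u_1\cdot dD^sw .
\]
In Step 3 we use the competitor $\big(u+\zeta(w-u_0),K_1\cup H\big)$. We have $\delta(\zeta u_0)=0$ and
\[
\|\zeta(w-u_0)\|^2\le\|w-u_0\|^2+C\|w-u_0\|^2_{W^{1,2}(R)} ,
\]
so the same computation yields \eqref{eq:compare2}.

The first bound in \eqref{eq:far} follows from the formula $u_0=-\dive(G*\mu)$, because $\mu$ is supported in $B_1$ and has mass at most $2MA$. For the second, observe that for $y,z\in B_1$ and every $n\geq 2$,
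\[
\int_{B_2}|x-y|^{1-n}|x-z|^{1-n}\,dx\le C|y-z|^{\frac32-n}.
\]
Set $\varrho:=A^{1/(n-1)}$. Applying Proposition \ref{properties}(iii) on dyadic annuli inside $B_\varrho(y)$, we find
\[
\int_{K_0}|y-z|^{\frac32-n}\,d\H^{n-1}(z)\le C\varrho^{\frac12}+A\varrho^{\frac32-n}\le C\varrho^{\frac12}.
\]
Since $|u_0(x)|\le CM\int_{K_0}|x-y|^{1-n}\,d\H^{n-1}(y)$, Fubini's theorem gives $\int_{B_2}u_0^2\le CM^2A\varrho^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:top} and Proposition \ref{properties}(iii), it suffices to bound $A$ from below. We assume that $A$ is small, depending only on $n$ and $M$, and derive a contradiction. Set
\[
Z:=\int\big(D^2u_1(x)\,x\big)\cdot d\mu(x).
\]

\medskip\noindent
\textit{Step 1: removal.} Taking $w=0$ and $H=\emptyset$ in \eqref{eq:compare2} and using \eqref{eq:far}, we get $A\le E+CM^2A^2$. Hence, for $A$ small,
\begin{equation}\label{eq:AE}
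(n-1)A\le\big(n-\tfrac12\big)E,\qquad\text{and in particular}\qquad A\le2E .
\end{equation}

\medskip\noindent
\textit{Step 2: dilation.} For $\lambda$ close to $1$, take $w(x)=u_0(x/\lambda)$ and $H=\lambda K_0$. Then \eqref{eq:compare2} reads
\[
\lambda^{n-2}E-2\lambda^{n-1}\int\nabla u_1(\lambda x)\cdot d\mu(x)+\lambda^{n-1}A+O\big((\lambda-1)^2\big)\ge A-E ,
\]
with equality at $\lambda=1$. Differentiating at $\lambda=1$, we obtain
\[
(n-2)E-2(n-1)E-2Z+(n-1)A=0 .
\]
Thus $2Z=(n-1)A-nE$, and \eqref{eq:AE} gives
\begin{equation}\label{eq:Z}
Z\le-E/4 .
\end{equation}

\medskip\noindent
\textit{Step 3: translation with modulation.} Fix $\tau\in(0,1)$. For small $h\in\R^n$, take $H=K_0+h$ and define $w$ by
\[
w(x+h)=\big(1-\tau\,\zeta(x)\,h\cdot x\big)\,u_0(x).
\]
We average the terms of \eqref{eq:compare2} over the sphere $\{|h|=s\}$. By translation invariance, the average of $\|w\|^2$ is
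\[
E+\frac{\tau^2s^2}n\sum_{i=1}^n\|\zeta x_iu_0\|^2 .
\]
Next,
\[
\int\nabla u_1\cdot dD^sw=\int(1-\tau\,h\cdot x)\,\nabla u_1(x+h)\cdot d\mu(x).
\]
By the mean value property of $\nabla u_1$ and a Taylor expansion, the average of this term is
\[
E-\frac{\tau s^2}nZ+o(s^2).
\]
Finally, $\H^{n-1}(H)=A$, and $\|w-u_0\|_{W^{1,2}(R)}\le CsMA$ by \eqref{eq:far}. Inserting these facts in \eqref{eq:compare2}, dividing by $s^2$, and letting $s\to0$, we get
\[
-2\tau Z\le\tau^2\sum_{i=1}^n\|\zeta x_iu_0\|^2+CM^2A^2 .
\]
By \eqref{eq:far} and \eqref{eq:AE}, for $A$ small the sum is at most
\[
C\Big(E+\int_{B_2}u_0^2\Big)\le C_1E,
\]
where $C_1\ge1$ is dimensional. Hence, by \eqref{eq:Z},
\[
\frac\tau2E\le C_1\tau^2E+CM^2A^2 .
\]
Choosing $\tau=1/(4C_1)$ and using \eqref{eq:AE} once more, we conclude that
\[
A\le2E\le CM^2A^2 .
\]
Since $A>0$, this is impossible when $A$ is small.
\end{proof}

\begin{thebibliography}{99}

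\bibitem{AFH} L. Ambrosio, N. Fusco, J. E. Hutchinson, \emph{Higher integrability of the gradient and dimension of the singular set for minimisers of the Mumford-Shah functional}, Calc. Var. Partial Differential Equations 16 (2003), 187--215.

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Bon} A. Bonnet, \emph{On the regularity of edges in image segmentation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996), 485--528.

\bibitem{CGP} A. Chambolle, A. Giacomini, M. Ponsiglione, \emph{Crack initiation in brittle materials}, Arch. Ration. Mech. Anal. 188 (2008), 309--349.

\bibitem{Dav} G. David, \emph{Singular sets of minimizers for the Mumford-Shah functional}, Progress in Mathematics 233, Birkh\"auser, 2005.

\bibitem{Dea} F. Deangelis, \emph{Solution of the Mumford-Shah conjecture}, arXiv:2609.26732 (2026).

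\bibitem{DeG} E. De Giorgi, \emph{Free discontinuity problems in calculus of variations}, in Frontiers in pure and applied mathematics, North-Holland, 1991, 55--62.

\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, \emph{Existence theorem for a minimum problem with free discontinuity set}, Arch. Rational Mech. Anal. 108 (1989), 195--218.

\bibitem{DLF} C. De Lellis, M. Focardi, \emph{Higher integrability of the gradient for minimizers of the 2d Mumford-Shah energy}, J. Math. Pures Appl. 100 (2013), 391--409.

\bibitem{DLFbook} C. De Lellis, M. Focardi, \emph{The regularity theory for the Mumford-Shah functional on the plane}, EMS Monographs in Mathematics, EMS Press, 2025.

\bibitem{DPF} G. De Philippis, A. Figalli, \emph{Higher integrability for minimizers of the Mumford-Shah functional}, Arch. Ration. Mech. Anal. 213 (2014), 491--502.

\bibitem{Ear} S. Earnshaw, \emph{On the nature of the molecular forces which regulate the constitution of the luminiferous ether}, Trans. Cambridge Philos. Soc. 7 (1842), 97--112.

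\bibitem{Eng} R. Engelking, \emph{General topology}, Heldermann, 1989.

\bibitem{MuS} D. Mumford, J. Shah, \emph{Optimal approximations by piecewise smooth functions and associated variational problems}, Comm. Pure Appl. Math. 42 (1989), 577--685.

\bibitem{OAI} OpenAI, \emph{Interior regularity of planar Mumford-Shah minimizers}, preprint (2026), github.com/openai/math.

\end{thebibliography}

\end{document}
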